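\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,xspace,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}{Question}
\newcommand{\clique}{\textsc{Congested Clique}\xspace}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\poly}{\mathop{\mathrm{poly}}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{Exact Multi-Source Shortest Paths and Additive APSP\\ in Polylogarithmic Time in the Congested Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give randomized $\poly(\log n)$-round algorithms in the \clique model for the following problems on $n$-vertex graphs:
\begin{itemize}
\item \emph{Exact} shortest paths from $O(\sqrt n)$ sources in weighted \emph{directed} graphs, with negative weights allowed.
\item All-pairs shortest paths (APSP) in unweighted undirected graphs, with a \emph{purely additive} error of $O(\log\log n)$.
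\end{itemize}
Previous algorithms for both problems take polynomially many rounds, as do those for single-source reachability. Both results follow from one theorem: exact distances from $\sigma$ sources in a graph with $m$ edges can be computed in $\tO((m\sigma^2)^{1/3}/n+1)$ rounds. Up to polylogarithmic factors, this is the known cost of a single Bellman--Ford step from these sources.

The proof has two parts. We first build an exact hopset with polylogarithmic hopbound, by finding small vertex sets that capture pieces of long shortest paths and whose squared sizes sum to $\tO(n^2)$. We then show how many sources can traverse this dense hopset while multiplying only by the original adjacency matrix.
\end{abstract}

\section{Introduction}

In the \clique model \cite{LPPP}, $n$ nodes communicate all-to-all with short messages and jointly solve a problem on an $n$-vertex graph. Progress on shortest paths in this model has been very uneven.

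\paragraph{Approximate Distances in Undirected Graphs.}
Censor-Hillel, Dory, Korhonen and Leitersdorf \cite{CDKL} computed $(1+\epsilon)$-approximate multi-source shortest paths (MSSP) from $O(\sqrt n)$ sources, and constant-approximate APSP, in polylogarithmic time. Dory and Parter \cite{DP} reduced the time to $\poly(\log\log n)$ in unweighted graphs. They also obtained a $(1+\epsilon,\beta)$-approximation of APSP with $\beta=O(\frac{\log\log n}{\epsilon})^{\log\log n}$. Later work gave an $O(\log n)$-approximation in $O(1)$ rounds \cite{DFKL,CZ}, and an $O(1)$-approximation for weighted graphs in $O(\log\log\log n)$ rounds \cite{BCCDL}. All these algorithms replace a path by a slightly longer detour. This requires both symmetry and room for error.

\paragraph{Exact and Directed Distances.}
If either of the two is missing, the known bounds are polynomial. Exact single-source shortest paths (SSSP) takes $\tO(n^{1/6})$ rounds in weighted undirected graphs \cite{CDKL}. Matrix multiplication gives exact APSP in weighted directed graphs in $\tO(n^{1/3})$ rounds, and reachability and approximate directed distances in $n^{1-2/\omega+o(1)}$ rounds \cite{CKKLPS}. The last bound is $O(n^{0.158})$, or $n^{1/9+o(1)}$ with the recently announced bound $\omega\le 9/4$ \cite{OAI}. Dory and Parter close their paper by asking for faster algorithms for exact and for directed shortest paths.

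\begin{question}\label{q1}
Can exact or directed shortest paths be computed in sub-polynomial time?
\end{question}

They also ask whether the additive term $\beta$ can be reduced, for instance to $\poly(\log n)$. The strongest form of this question removes the multiplicative error as well.

\begin{question}\label{q2}
Can APSP be approximated with a small, purely additive error in sub-polynomial time?
\end{question}

We answer both questions with polylogarithmic algorithms.

\subsection{Our Contributions}

Throughout, weights are integers of absolute value at most $\poly(n)$, and there are no negative cycles. The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$.

\paragraph{Exact MSSP.} Our main result is the following.

\begin{theorem}[Exact MSSP]\label{thm:mssp}
Let $G$ be a weighted directed graph with $n$ vertices and $m$ edges, and let $S$ be a set of $\sigma$ sources. There is a randomized \clique algorithm that w.h.p.\ computes the exact distances from $S$ to all vertices in
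\[
\tO\left(\frac{m^{1/3}\sigma^{2/3}}{n}+1\right)
\]
rounds. Edges leaving a source of in-degree zero need not be counted in $m$.
\end{theorem}

In particular, exact distances from $O(\sqrt n)$ sources take $\poly(\log n)$ rounds in \emph{every} graph. Hence so do reachability, breadth-first search and negative-weight SSSP. The time remains polylogarithmic for $n/k$ sources in graphs with $nk^2$ edges. For comparison, the source detection algorithm of \cite{CDKL} finds shortest paths of at most $d$ hops in $O((m^{1/3}\sigma^{2/3}/n+1)\,d)$ rounds. Theorem~\ref{thm:mssp} replaces the factor $d$, which can be as large as $n$, by $\poly(\log n)$.

\paragraph{Additive APSP.} The full tradeoff between sources and edges gives the following.

\begin{theorem}[Additive APSP]\label{thm:add}
Let $0\le k\le\lceil\log\log n\rceil$ be an integer. In unweighted undirected graphs, estimates with $d(u,v)\le\delta(u,v)\le d(u,v)+2k$ for all pairs can be computed w.h.p.\ in $\tO\bigl(n^{1/(3(2^{k+1}-1))}\bigr)$ rounds. In particular, additive error $2\lceil\log\log n\rceil$ takes $\poly(\log n)$ rounds.
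\end{theorem}

\paragraph{Exact hopsets.} Both theorems rest on the following construction.

\begin{theorem}[Exact Hopsets]\label{thm:hopset}
For every weighted directed graph $G$, one can compute w.h.p.\ in $\poly(\log n)$ rounds a set $H$ of weighted edges with the following properties. Adding $H$ changes no distance, and whenever $u$ reaches $v$, some shortest $u$--$v$ path in $G\cup H$ has $O(\log^{16}n)$ edges.
\end{theorem}

The exponents of $\log n$ in our bounds are large constants, which we have not tried to optimize.

\subsection{Our Techniques}

\paragraph{Shortcutting inside containers.}
Sparse exact hopsets with small hopbound do not exist in general \cite{Hesse,BFHHS}. The \clique can store a dense hopset, so the difficulty is only to compute one. Squaring the adjacency matrix shortcuts \emph{every} two-edge path, and no sub-polynomial algorithm for this is known. We need much less. It suffices to shortcut \emph{one} place on each shortest path of $K=\poly(\log n)$ edges, and then repeat.

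To do so, we look for vertex sets of size $\tO(\sqrt n)$, called containers, such that each of these paths has two consecutive edges in some container. A single node can process a container. The network moves $n^2$ words per round, so the squared sizes of the containers must sum to $\tO(n^2)$. Any excess, even a factor of $n^{o(1)}$, would appear in the round complexity. We meet this budget through a structure lemma. Unless a random pivot already shortcuts a long shortest path, the path has a piece that stays among few vertices once the search is directed towards a random target, possibly with the help of one more random vertex.

\paragraph{Traversing a dense hopset from many sources.}
Bellman--Ford on the hopset is fast only for $\tO(\sqrt n)$ sources. For more sources, we unpack the hopset into trees, so that each shortest path consists of a few tree paths. A tree path has $O(\log n)$ light edges, which are crossed by Bellman--Ford steps in the sparse input graph. The rest of it can be predicted by following heavy edges. A short signature, carried with each distance estimate, tells a source which trees to consult.

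\paragraph{Comparison to existing constructions.}
The closest work we know of concerns parallel reachability. Kogan and Parter \cite{KP} obtain polylogarithmic depth with $\tO(T^{\omega/2})$ work, where $T$ is the size of the transitive closure. For a dense closure this equals the cost of matrix multiplication. The algorithms of \cite{Fin18,JLS,ABPS} have near-linear work and polynomial depth. From this line of work we take the idea of recursing on subproblems defined by random pivots.

Several other ingredients have classical origins. Our pivots act as the landmarks of $A^*$ search \cite{GH}, and they limit the number of good midpoints as in Fineman's betweenness reduction \cite{Fin24}. The partition in Section~\ref{sec:partition} combines shifted clustering \cite{MPX} with the sampling behind least-element lists \cite{Cohen}. Section~\ref{sec:mssp} uses heavy paths \cite{ST}, and it exploits shared subpaths of unique shortest paths in the spirit of \cite{DI}. Section~\ref{sec:add} is the scheme of Dor, Halperin and Zwick \cite{DHZ} with different degree thresholds.

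\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Logarithms are base $2$, and $n$ is sufficiently large. An event holds w.h.p.\ if it fails with probability at most $n^{-c}$, for a constant $c$ of our choice. The letter $c$ always denotes a sufficiently large constant. Sampling \emph{at rate $p$} means keeping each element independently with probability $\min\{1,p\}$. A sample at rate $c\log n/k$ meets any fixed set of at least $k$ elements w.h.p.

\paragraph{Model.}
There is one node per vertex, which initially knows its incident edges. In each round, every node may send a word of $O(\log n)$ bits to every other node. At the end, each vertex should know its distances from the sources.

\paragraph{Sorting and lookups.}
Suppose each node holds $\tO(n)$ records of $\tO(1)$ words. Lenzen's algorithms \cite{Lenzen} sort these records, or route them to destinations that each receive $\tO(n)$ records, in $\tO(1)$ rounds. By the standard reductions to sorting (see, e.g., \cite{GSZ}), the same bound holds for prefix sums, for finding the minimum record with each key, and for answering $\tO(n)$ lookups per node in a table of $\tO(n^2)$ records. We use these operations freely.

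\paragraph{Sparse matrix multiplication.} We need one result from \cite{CDKL}.

\begin{theorem}[\cite{CDKL}]\label{thm:mm}
Let $M_1,M_2$ be $n\times n$ matrices over a semiring whose elements fit in $O(1)$ words. Suppose that $M_1$, $M_2$ and the Boolean product of their supports have at most $n\rho_1$, $n\rho_2$ and $n\rho_3$ non-zero entries respectively, for known $\rho_i\ge1$. Then $M_1M_2$ can be computed in $O((\rho_1\rho_2\rho_3)^{1/3}/n^{2/3}+1)$ rounds.
\end{theorem}

\paragraph{Completing the graph.}
Let $W\ge1$ bound the absolute values of the weights. Give each missing edge the weight $2nW$, and set $w(x,x)=0$. This creates no negative cycle. If $u$ reaches $v$ in the input graph, then their distance is unchanged and their shortest paths use no new edge. Otherwise their distance exceeds $nW$. We may therefore work with the completed graph.

\paragraph{Shortcuts.}
A \emph{shortcut} is an edge $(x,z)$ together with a walk from $x$ to $z$, called its \emph{witness}. Its weight is the length of the witness. A set of shortcuts \emph{improves} a shortest path $P$ if some subpath of $P$ can be replaced by a sequence of shortcuts that has fewer edges and the same length.

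\section{Exact Hopsets}\label{sec:hopset}

In this section $G=(V,w)$ is complete, and $q=\lfloor n^{1/8}\rfloor$. The main step shrinks the instance by a factor of about $q$, with only a polylogarithmic increase in total size.

\begin{lemma}[Containers]\label{lem:cont}
Let $X\subseteq V$ have size $N\ge\sqrt n$. Let $2\le L'\le\poly(\log n)$, and let $L=\lceil c\log^4n\rceil L'$. There is a randomized procedure that outputs a family $\cC$ of subsets of $X$, and $\tO(N^2)$ shortcuts whose witnesses have at most $L$ edges. W.h.p.\ the following hold.
\begin{enumerate}
\item Every $C\in\cC$ has size $\tO(N/q)$.
\item $\sum_{C\in\cC}|C|^2=\tO(N^2)$.
\item Let $P$ be a fixed shortest path of $G$ with $L$ edges and all vertices in $X$. Either the shortcuts improve $P$, or some $C\in\cC$ contains a subpath of $P$ with $L'$ edges.
\end{enumerate}
\end{lemma}

We prove the lemma in Sections~\ref{sec:structure}--\ref{sec:alg} and implement it in Section~\ref{sec:impl}. We work in the layered graph on $U=X\times\{0,\dots,L\}$, which has an edge of weight $w(x,z)$ from $(x,i)$ to $(z,i+1)$ for all $x,z\in X$. Note that $|U|=\tO(N)$ and $|U|\le n^2$. Until Section~\ref{sec:impl}, $d$ denotes distance in the layered graph. Thus $d(u,z)$ is finite exactly when $u=z$ or $u$ lies in an earlier layer than $z$.

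We write $P=(v_0,\dots,v_L)$ and place $v_j$ in layer $j$. Walks in the layered graph project to walks in $G$, so $P$ is a shortest path in the layered graph too.

A \emph{sweep} takes a function $f:U\to\mathbb Z\cup\{\infty\}$ and computes either $\min_x(f(x)+d(x,z))$ for all $z$, or $\min_z(d(x,z)+f(z))$ for all $x$, together with the minimizers. It consists of $L$ min-plus products of a vector with the weight matrix of $X$ or its transpose.

\subsection{Warm-up: where the quadratic bound comes from}

For $j\le t$ and a vertex $y$ with $d(v_t,y)<\infty$, define
\[
E_{j,t}(y)=\{z\in U:\ d(v_j,z)+d(z,y)\le d(v_j,v_t)+d(v_t,y)\}.
\]
These are the vertices through which $v_j$ reaches $y$ at least as cheaply as through $v_t$. The set contains $v_j,\dots,v_t$.

Suppose that $k$ different vertices $y$ satisfy $|E_{j,t}(y)|\le 2k$. A sample of $\tO(N/k)$ targets then contains one of them. For this target, $v_j,\dots,v_t$ are among the $2k$ vertices nearest to $v_j$ under the potential $d(\cdot,y)$. We will see that this lets us partition $U$ into parts of size $\tO(k)$, one of which contains a long subpath. The squared sizes in one partition sum to $\tO(Nk)$. Over all the targets they sum to $\tO(N^2)$, for any value of $k$.

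Such a $k$ need not exist in the range we can afford. The next lemma shows that in that case one additional vertex helps, and leaves polynomial room to spare.

\subsection{The structure of a long shortest path}\label{sec:structure}

Set
\[
a=N/q,\qquad b=N/q^4\ge1,\qquad \ell=4\lceil\log n\rceil L'.
\]
For a vertex $p$ in a layer before $L$, define
\[
H_j(p)=\{z\in U:\ d(v_j,z)+d(p,v_L)\le d(v_j,v_L)+d(p,z)\}.
\]
In particular, $H_j(p)$ contains every $z$ with $d(p,z)=\infty$. By the triangle inequality it also contains $v_j,\dots,v_L$.

\begin{lemma}\label{lem:structure}
Suppose that $A\subseteq U$ meets every set of the form $\{z: d(u,z)+d(z,y)\le\rho\}$ that has more than $a$ elements. Then one of the following holds, where $t=j+\ell$ and $y$ ranges over vertices with $d(v_t,y)<\infty$.
\begin{enumerate}[(i)]
\item For some $p\in A$ and $j\le L-3$, we have $d(v_j,p)+d(p,v_L)=d(v_j,v_L)$.
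\item For some $j$ and some real $k\in[b,a]$, at least $k$ vertices $y$ satisfy $|E_{j,t}(y)|\le2k$.
\item For some $j$ and some $p\in A$ in a layer before $L$, at least $a/2$ vertices $y$ satisfy $|E_{j,t}(y)\cap H_j(p)|\le b$.
\end{enumerate}
\end{lemma}

The sets defined in the proof are used only in the analysis. Let $A'$ consist of the vertices of $A$ in layers before $L$. For $B\subseteq A'$ and $0\le j\le L-2$, let
\[
R_B(j)=\{z\text{ in a layer before }L:\ d(v_j,z)<\infty\}\ \cap\ \bigcap_{p\in B}H_j(p),
\qquad r_B(j)=|R_B(j)|.
\]

\begin{claim}\label{cl:mono}
We have $R_B(j+1)\subseteq R_B(j)$. If $j\le t$ and $y\in R_B(t)$, then $E_{j,t}(y)\subseteq R_B(j)$.
\end{claim}

\begin{proof}
The first statement follows from $d(v_j,z)\le d(v_j,v_{j+1})+d(v_{j+1},z)$ and $d(v_j,v_L)=d(v_j,v_{j+1})+d(v_{j+1},v_L)$.

For the second, let $z\in E_{j,t}(y)$. Both $d(v_j,z)$ and $d(z,y)$ are finite, so $z$ lies in a layer before $L$. Let $p\in B$. If $d(p,z)=\infty$ then $z\in H_j(p)$. Otherwise $d(p,y)\le d(p,z)+d(z,y)$, and hence
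\begin{align*}
d(v_j,z)-d(p,z)&\le d(v_j,v_t)+d(v_t,y)-d(z,y)-d(p,z)\\
&\le d(v_j,v_t)+d(v_t,y)-d(p,y)\\
&\le d(v_j,v_t)+d(v_t,v_L)-d(p,v_L)=d(v_j,v_L)-d(p,v_L).
\end{align*}
The last inequality uses $y\in H_t(p)$.
\end{proof}

Let $D=\ell\lceil\log N\rceil$. The next claim says that adding one vertex to $B$ cannot move the last position with a large set $R_B$ very far.

\begin{claim}\label{cl:cliff}
Suppose that (ii) and (iii) fail. If $t\ge2D$ and $r_B(t)\ge a/2$, then $r_{B\cup\{p\}}(t-2D)>a$ for every $p\in A'$.
\end{claim}

\begin{proof}
Write $B'=B\cup\{p\}$. By Claim~\ref{cl:mono}, every $y\in R_B(t)$ satisfies
\[
E_{t-\ell,t}(y)\cap H_{t-\ell}(p)\subseteq R_{B'}(t-\ell).
\]
Since (iii) fails, $r_{B'}(t-\ell)>b$.

Suppose that $r_{B'}(t-\ell-D)\le a$. Then all values of $r_{B'}$ between positions $t-\ell-D$ and $t-\ell$ lie in $[b,a]$. Cut this range into $\lceil\log N\rceil$ intervals of length $\ell$. As $a/b<N$, one of them, say $[j,j+\ell]$, has $r_{B'}(j)\le2r_{B'}(j+\ell)$. By Claim~\ref{cl:mono}, the vertices of $R_{B'}(j+\ell)$ then satisfy (ii) with $k=r_{B'}(j+\ell)$, a contradiction. Hence $r_{B'}(t-2D)\ge r_{B'}(t-\ell-D)>a$.
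\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
Assume that (ii) and (iii) fail. We grow $B$ greedily until we find a position $t\ge\ell$ with $r_{A'}(t)\ge a/2$.

\emph{The potential.} Call a pair $(z,j)$ \emph{alive} if $z\in R_B(j)$. Let $\kappa(z,j)$ be the number of $p\in A'$ with $z\notin H_j(p)$. There are at most $I=L|U|$ pairs. Set $\tau=\lceil\log I\rceil$ and
\[
\Phi(B)=\sum_{(z,j)\text{ alive}}\kappa(z,j)^\tau .
\]
This is an integer, and $\Phi(\emptyset)\le I|U|^\tau=e^{O(\log^2n)}$. If $\Phi(B)=0$, then $R_B(j)=R_{A'}(j)$ for all $j$.

\emph{One step.} Suppose that $\Phi(B)>0$, and fix $t$ with $r_B(t)>0$. Let $\kappa^*$ be the largest value of $\kappa$ on an alive pair. For $p\in A'$, let $\varphi(p)$ be the fraction of $\Phi$, and $\psi(p)$ the fraction of $R_B(t)$, that is removed by adding $p$ to $B$.

The sum $\sum_p\psi(p)$ is the average of $\kappa(\cdot,t)$ over $R_B(t)$, so it is at most $\kappa^*$. The pairs with $\kappa<\kappa^*/2$ contribute at most $I2^{-\tau}(\kappa^*)^\tau\le(\kappa^*)^\tau$ to $\Phi$. So the other pairs contribute at least half of $\Phi$, and
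\[
\sum_p\varphi(p)=\frac{\sum_{\text{alive}}\kappa^{\tau+1}}{\sum_{\text{alive}}\kappa^{\tau}}\ge\frac{\kappa^*}{4}.
\]
Hence some $p$ has $\varphi(p)>0$ and $\varphi(p)\ge\psi(p)/4$. Adding this $p$ strictly decreases $\Phi$, and multiplies it by at most $e^{-\psi(p)/4}$.

\emph{The process.} Start with $B=\emptyset$ and $t=L-2$. Then $r_B(t)\ge N>a$, since $R_\emptyset(t)$ contains layer $L-1$. While $\Phi>0$, perform the step above. Whenever a step brings $r_B(t)$ below $a/2$, end the current \emph{phase} and replace $t$ by $t-2D$. By Claim~\ref{cl:cliff}, every phase starts with $r_B(t)>a$.

The steps of a completed phase satisfy $\prod(1-\psi)<1/2$, and therefore $\sum\psi>1/2$. So each completed phase multiplies $\Phi$ by at most $e^{-1/8}$, and there are $O(\log^2n)$ phases. In total $t$ decreases by $O(D\log^2n)=O(L'\log^4n)$. For a large enough constant in the definition of $L$, we have $t\ge2D$ throughout. The process ends with $\Phi=0$ and $r_{A'}(t)=r_B(t)\ge a/2$.

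\emph{Conclusion.} Let $j=t-\ell\le L-3$. Since (ii) fails for $k=a/2$, some $y\in R_{A'}(t)$ has $|E_{j,t}(y)|>a$. So $E_{j,t}(y)$ contains some $p\in A$. By Claim~\ref{cl:mono}, $p\in R_{A'}(j)$. In particular $p\in A'$ and $p\in H_j(p)$. This says that $d(v_j,p)+d(p,v_L)\le d(v_j,v_L)$, which gives (i).
\end{proof}

\subsection{Partitioning by a potential}\label{sec:partition}

A \emph{frame} consists of a partition $U=U_0\cup U_1\cup U_2$, a function $\pi:U_1\cup U_2\to\mathbb Z\cup\{\infty\}$ with polynomially bounded finite values, and a number $k\ge1$. A shortest path $Q=(u_0,\dots,u_\ell)$ in the layered graph is \emph{confined} by the frame if, for each $i\in\{1,2\}$, there is an integer $\rho_i$ such that the set
\begin{equation}\label{eq:ball}
\{z\in U_i:\ d(u_0,z)+\pi(z)\le\rho_i\}
\end{equation}
has at most $k$ elements and contains all the vertices of $Q$ that lie in $U_i$.

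\begin{lemma}\label{lem:partition}
Given a frame, four sweeps suffice to compute random disjoint subsets of $U$, called parts, with the following properties.
\begin{enumerate}
\item W.h.p.\ every part has $O(k\log n)$ vertices outside $U_0$.
\item For a fixed confined path $Q$, with probability $\Omega(1/\log^2n)$ some part contains a subpath of $Q$ with $L'$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda=\poly(n)$ be an integer exceeding all finite values $d(x,z)+\pi(z)$. We may assume that $\rho_i<\Lambda$. For $i=1,2$, independently, do the following.
\begin{itemize}
\item Sample $Z_i\subseteq U_i$ at rate $1/(2k)$. For all $x\in U$, compute
\[
\alpha_i(x)=\min\Bigl\{\Lambda,\ \min_{z\in Z_i}\bigl(d(x,z)+\pi(z)\bigr)\Bigr\}.
\]
\item Choose $e_i$ uniformly from $\{1,\dots,2\lceil\log n\rceil+2\}$, and sample $S_i\subseteq U$ at rate $2^{-e_i}$. For all $z\in U$, compute
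\[
\beta_i(z)=\min_{x\in S_i}\bigl(d(x,z)-\alpha_i(x)\bigr)
\]
and a minimizer $c_i(z)$.
\end{itemize}
Discard $z$ if $\beta_1(z)$ or $\beta_2(z)$ is infinite. Also discard $z\in U_i$, for $i\in\{1,2\}$, if $\beta_i(z)+\pi(z)\ge0$. Group the remaining vertices into parts by the pair $(c_1(z),c_2(z))$.

\emph{Size.} Consider the part labeled $(x_1,x_2)$. Each of its vertices $z\in U_i$ satisfies $d(x_i,z)+\pi(z)<\alpha_i(x_i)$. So $z$ precedes all of $Z_i$ when $U_i$ is sorted by $d(x_i,\cdot)+\pi(\cdot)$. W.h.p., for every $x\in U$, only $O(k\log n)$ vertices precede $Z_i$ in the order defined by $x$.

\emph{Capturing a subpath.} With probability at least $1/4$, both samples $Z_i$ miss their sets \eqref{eq:ball}. Then $\alpha_i(u_0)>\rho_i$ for $i=1,2$. Fix such samples, and for $0\le h\le\ell$ let
\[
X_i(h)=\{x\in U:\ d(x,u_h)-\alpha_i(x)<d(u_0,u_h)-\rho_i\}.
\]
We have $u_0\in X_i(0)$. Since $Q$ is a shortest path, the triangle inequality gives $X_i(h)\subseteq X_i(h+1)$.

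The product $|X_1(h)||X_2(h)|$ lies in $[1,n^4]$, and $\ell=4\lceil\log n\rceil L'$. So the product at most doubles on some interval $[h,h']$ with $h'=h+L'$. Hence $|X_i(h')|\le2|X_i(h)|$ for both $i$.

With probability $\Omega(1/\log^2n)$, both exponents satisfy $2|X_i(h')|\le2^{e_i}<4|X_i(h')|$. Given this, for each $i$, the probability that $S_i\cap X_i(h')$ is a single vertex $x_i$, and that $x_i\in X_i(h)$, is at least
\[
|X_i(h)|\,2^{-e_i}\,(1-2^{-e_i})^{|X_i(h')|}\ge1/16.
\]
Suppose this happens for both $i$, and let $h\le g\le h'$. Then $x_i$ is the only vertex of $S_i$ in $X_i(g)$. Therefore $c_i(u_g)=x_i$ and $\beta_i(u_g)<d(u_0,u_g)-\rho_i$. If $u_g\in U_i$, confinement gives $\beta_i(u_g)+\pi(u_g)<0$. So $u_g$ is not discarded, and $u_h,\dots,u_{h'}$ all lie in the part labeled $(x_1,x_2)$.
\end{proof}

\subsection{Algorithm for containers}\label{sec:alg}

The procedure of Lemma~\ref{lem:cont} is as follows.

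\begin{enumerate}
\item Sample $A,Y\subseteq U$ at rate $c\log n/a$. For each $k\in\{b,2b,4b,\dots\}$ with $k\le a$, sample $Y_k\subseteq U$ at rate $c\log n/k$. All samples are independent. Compute the distances to and from every sampled vertex.
\item For all $p\in A$ and $z\in U$, take a shortest walk from $z$ to $p$ and one from $p$ to $z$, when they exist. Output their projections to $X$ as shortcuts.
\item For each $k$ and each $y\in Y_k$, form a \emph{frame of type I}. It has $U_1=U$, $\pi(z)=d(z,y)$ and parameter $4k$.
\item For each $y\in Y$ and $p\in A$, sort $U$ by $g(z)=d(p,z)+d(z,y)$. Cut the sorted list into $q^2$ blocks of size at most $\lceil|U|/q^2\rceil$. For each block, form a \emph{frame of type II} with parameter $b$:
\begin{itemize}
\item $U_0$ is the block itself.
\item $U_1$ is the union of the later blocks, and on it $\pi(z)=d(z,y)$.
\item $U_2$ is the union of the earlier blocks, and on it $\pi(z)=-d(p,z)$ if this is finite, and $\pi(z)=\infty$ otherwise.
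\end{itemize}
\item Apply Lemma~\ref{lem:partition} to each frame $c\log^3n$ times, independently. Let $\cC$ consist of the projections to $X$ of all the parts.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:cont}]
\emph{Size analysis.} W.h.p.\ $|A|,|Y|=\tO(q)$ and $|Y_k|=\tO(N/k)$. So there are $\tO(Nq)$ shortcuts, and $\tO(q^4)$ frames of each type.

A frame of type I with $y\in Y_k$ yields parts of size $\tO(k)\le\tO(N/q)$. Their squared sizes sum to $\tO(Nk)$. Summing over $y\in Y_k$ and the $O(\log n)$ values of $k$ gives $\tO(N^2)$.

A frame of type II yields parts of size at most $\tO(b)+|U_0|\le\tO(N/q)$. The parts of one run are disjoint, so their squared sizes sum to at most
\[
\tO(b)\,|U|+2|U_0|^2=\tO(N^2/q^4).
\]
Summing over the $\tO(q^4)$ frames again gives $\tO(N^2)$.

\emph{Correctness.} There are at most $|U|^3$ sets of the form considered in Lemma~\ref{lem:structure}, so its hypothesis holds w.h.p. Fix $A$. In case (i), two shortcuts through $p$ replace at least three edges of $P$, and $P$ is improved.

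In the other two cases, let $Q=(v_j,\dots,v_t)$. We show that w.h.p.\ some frame confines $Q$. One of the $c\log^3n$ runs on that frame then succeeds w.h.p. In both cases we use
\[
\rho_1=d(v_j,v_t)+d(v_t,y)
\]
for a suitable sampled vertex $y$.

\emph{Case (ii).} Let $k'$ be the largest number in $\{b,2b,4b,\dots\}$ that is at most $k$. W.h.p.\ some $y\in Y_{k'}$ has $|E_{j,t}(y)|\le2k\le4k'$. In the type I frame of $y$, the set \eqref{eq:ball} for $i=1$ is exactly $E_{j,t}(y)$, and $U_2$ is empty. So $Q$ is confined.

\emph{Case (iii).} W.h.p.\ some $y\in Y$ has $|E_{j,t}(y)\cap H_j(p)|\le b$. Let
\[
\rho_2=d(v_j,v_L)-d(p,v_L),\qquad\theta=\rho_1-\rho_2.
\]
Among the type II frames of $(y,p)$, take one in which $g\le\theta$ on $U_2$ and $g>\theta$ on $U_1$. The block containing the last vertex with $g\le\theta$ gives such a frame, and so does the first block if there is no such vertex.

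For $i=1$, the set \eqref{eq:ball} is $U_1\cap E_{j,t}(y)$. Let $z$ belong to it. If $d(p,z)=\infty$ then $z\in H_j(p)$. Otherwise, subtracting $g(z)>\theta$ from $d(v_j,z)+d(z,y)\le\rho_1$ gives $d(v_j,z)-d(p,z)<\rho_2$. So again $z\in H_j(p)$.

For $i=2$, the distance $d(p,z)$ is finite on $U_2$, and the set \eqref{eq:ball} is $U_2\cap H_j(p)$. Let $z$ belong to it. Adding $g(z)\le\theta$ to $d(v_j,z)-d(p,z)\le\rho_2$ gives $z\in E_{j,t}(y)$.

Thus both sets lie in $E_{j,t}(y)\cap H_j(p)$ and have at most $b$ elements. Every vertex of $Q$ lies in $E_{j,t}(y)$ and in $H_j(p)$, so $Q$ is confined.
\end{proof}

\subsection{Constructing hopsets in the \clique}\label{sec:impl}

\begin{claim}\label{cl:impl}
Let $X_1,X_2,\dots$ be subsets of $V$ of size at least $\sqrt n$, with $\sum_i|X_i|^2=\tO(n^2)$. The procedure of Lemma~\ref{lem:cont} can be run on all of them together in $\tO(1)$ rounds.
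\end{claim}

\begin{proof}
On each $X_i$ the procedure performs $\tO(q^4)=\tO(\sqrt n)$ sweeps, in three batches: one for Step~1 and two for Step~5. It therefore stores $\tO(\sqrt n|X_i|)\le\tO(|X_i|^2)$ words for $X_i$, and $\tO(n^2)$ words in total. Apart from the sweeps, every step is a sampling, sorting, lookup or prefix-sum operation on this data.

A batch of sweeps consists of $L=\tO(1)$ stages. In each stage, $\tO(\sqrt n)$ vectors are multiplied by the weight matrix of $X_i$, for every $i$. Cut each matrix into blocks of side at most $\sqrt n$, and its vectors into groups of at most $\sqrt n$. A \emph{task} is one block together with one group. There are $\sum_i\tO(|X_i|^2/n)=\tO(n)$ tasks, so each node receives $\tO(1)$ of them.

A task reads $O(n)$ entries by lookups and produces $O(n)$ partial minima, which are then combined by key. Each value is accompanied by a walk that attains it. This costs a factor of $O(L)$ and supplies the minimizers and the witnesses.
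\end{proof}

\begin{lemma}\label{lem:seq}
There are $K=O(\log^{16}n)$ and $J=O(K\log n)$ for which one can compute, w.h.p.\ in $\tO(1)$ rounds, weight functions $w=w_0\ge w_1\ge\dots\ge w_J$ with the following properties.
\begin{enumerate}
\item For each pair $(x,z)$ and each $i<J$, a walk from $x$ to $z$ is stored that has at most $K$ edges and $w_i$-length $w_{i+1}(x,z)$. In particular, all the $w_i$ define the same distances.
\item Under $w_J$, every pair is joined by a shortest path with fewer than $K$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_4=2$ and $L_{r-1}=\lceil c\log^4n\rceil L_r$ for $r=4,\dots,1$, and set $K=L_0$. We describe how to obtain $w_{i+1}$ from $w_i$.

Let $\cC_0=\{V\}$. For $r=1,\dots,4$, apply Lemma~\ref{lem:cont} with weights $w_i$ and $L'=L_r$ to every set in $\cC_{r-1}$ of size at least $\sqrt n$. Let $\cC_r$ be the union of the resulting families. The sets that are not processed, including all of $\cC_4$, are called \emph{leaves}.

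By induction, the sets of $\cC_r$ have size $\tO(n/q^r)$ and their squared sizes sum to $\tO(n^2)$. So Claim~\ref{cl:impl} applies at each level, and every leaf has size $\tO(\sqrt n)$. Using prefix sums, assign the leaves to nodes so that the squared sizes at each node sum to $\tO(n)$. For each of its leaves $C$, a node looks up the weights inside $C$. For every pair in $C$, it outputs as a shortcut the best walk of at most two edges inside $C$. Finally, let $w_{i+1}(x,z)$ be the minimum of $w_i(x,z)$ and the weights of all shortcuts from $x$ to $z$, from the leaves and from all four levels. This takes $\tO(1)$ rounds and gives property~1.

Fix a $w_i$-shortest path with $K$ edges, and follow it down the recursion. Each level uses fresh randomness. W.h.p., either the path is improved at some level, or a subpath with at least two edges ends up in a leaf, where it is improved.

For each ordered pair, fix a $w_i$-shortest path with the least number $h$ of edges, and cut from it $\lfloor h/K\rfloor$ edge-disjoint subpaths of $K$ edges. W.h.p.\ all of these subpaths, over all pairs, are improved. So under $w_{i+1}$ the pair needs at most $h-\lfloor h/K\rfloor$ edges. This is at most $(1-\frac1{2K})h$ when $h\ge K$. Property~2 follows after $O(K\log n)$ iterations.
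\end{proof}

Theorem~\ref{thm:hopset} follows by applying Lemma~\ref{lem:seq} to the completed graph and taking as $H$ the pairs with $w_J(x,z)\le nW$. Running $K$ Bellman--Ford steps on $w_J$, with Theorem~\ref{thm:mm}, already gives exact distances from $O(\sqrt n)$ sources in $\tO(1)$ rounds.

\section{Exact Multi-Source Shortest Paths}\label{sec:mssp}

We now prove Theorem~\ref{thm:mssp} for every number of sources.

\paragraph{Unique shortest paths.}
In the completed graph, multiply all weights by $n^{c+1}$, and add to the weight of each edge an independent uniform integer from $\{1,\dots,n^c\}$. Call the result $G^+$, and from now on let $w$ and $d$ denote its weights and distances. All cycles of $G^+$ are positive. The original distances are recovered by dividing by $n^{c+1}$ and rounding down.

The isolation lemma \cite{MVV} states that if $M$ elements receive independent uniform weights from $\{1,\dots,R\}$, then a fixed non-empty family of subsets has a unique lightest member with probability at least $1-M/R$. Hence w.h.p.\ every ordered pair has a unique shortest path in $G^+$. We assume this below.

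\subsection{From hopsets to trees}

All trees are directed away from the root and consist of edges of $G^+$. A \emph{root path} is a path in a tree that starts at its root.

\begin{lemma}\label{lem:trees}
W.h.p., in $\tO(1)$ rounds each node $x$ can compute a tree $T_x$ rooted at $x$, such that every shortest path of $G^+$ is a concatenation of fewer than $K$ root paths of these trees.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:seq} to $G^+$. Node $x$ starts with the star of all edges $(x,z)$, weighted by $w_J$. For $i=J-1,\dots,0$, it looks up the stored walk of each edge of its current tree. These walks form a graph with at most $nK$ edges, weighted by $w_i$. Node $x$ replaces its tree by a shortest path tree of this graph, rooted at $x$.

No distance from $x$ increases in this process. So the path from $x$ to $z$ in the final tree $T_x$ has length at most $w_J(x,z)$. Given $u$ and $v$, take a $w_J$-shortest $u$--$v$ path with fewer than $K$ edges. Replace each of its edges $(x,z)$ by the root path of $T_x$ to $z$. The result is a walk in $G^+$ of length at most $d(u,v)$, so it is the unique shortest path.
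\end{proof}

A source does not know where these root paths begin. We next move their starting points to vertices that it can recognize.

\paragraph{Signatures.}
Give the vertices independent random priorities from $\{1,\dots,n^c\}$, and make them known to all nodes. They are distinct w.h.p. A vertex on a walk is a \emph{suffix minimum} if its priority is smaller than all later priorities on the walk. \emph{Prefix minima} are defined symmetrically. The \emph{signature} of a walk is its list of suffix minima. A path is \emph{led} by its first vertex if that vertex has the smallest priority on it.

On a fixed path, the $i$th vertex from the end is a suffix minimum with probability $1/i$, and these events are independent. So there is $\lambda=O(\log n)$ such that w.h.p.\ every shortest path, and every root path of every $T_x$, has at most $\lambda$ suffix minima and at most $\lambda$ prefix minima.

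The signature of a concatenation $QQ'$ can be computed from the signatures of $Q$ and $Q'$. Keep the entries for $Q$ whose priority is smaller than that of the first entry for $Q'$, and append the signature of $Q'$.

\begin{lemma}\label{lem:led}
W.h.p., in $\tO(1)$ rounds each node $h$ can compute a tree $F_h$ rooted at $h$, with the following property. Every shortest path of $G^+$ is a concatenation of $O(K\log n)$ pieces, each of which is either a single edge or a root path of some $F_h$ that is led by $h$.
\end{lemma}

\begin{proof}
For each $z$, and each suffix minimum $h\ne z$ of the root path of $T_x$ to $z$, node $x$ creates a record with key $(h,z)$. The record holds the length of the path from $h$ to $z$ in $T_x$, and the last edge of that path with its weight. Each node creates at most $\lambda n$ records.

For each key, keep a record of minimum length, denote that length by $\mu(h,z)$, and send the record to $h$. Set $\mu(h,h)=0$. Let $F_h$ consist of the edges in the records received by $h$.

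Suppose the record kept for $(h,z)$ came from $T_x$ and has edge $(z',z)$. Then either $z'=h$, or $x$ also created a record for $(h,z')$. In both cases $\mu(h,z')+w(z',z)\le\mu(h,z)$. All cycles are positive, so these edges form no cycle, and $F_h$ is a tree rooted at $h$.

Let $Q$ be a shortest path that lies in some $T_x$ and is led by its first vertex $h$. For each $z\ne h$ on $Q$, node $x$ creates a record for $(h,z)$ of length $d(h,z)$. The record that is kept therefore also comes from a shortest path, and by uniqueness it holds the edge of $Q$ entering $z$. So $Q$ is a root path of $F_h$.

Finally, split any shortest path into fewer than $K$ root paths by Lemma~\ref{lem:trees}. In each of them, remove the edges that enter its prefix minima. This leaves at most $\lambda$ subpaths, each led by its first vertex. These subpaths and the removed edges are the required pieces.
\end{proof}

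\subsection{The algorithm}

\paragraph{Jumps.}
In $F_h$, each internal vertex marks as \emph{heavy} the edge to one child with the largest subtree. The other edges are \emph{light}. A root path has at most $\log n$ light edges. For $u\in F_h$ and $0\le i\le\log n$, the \emph{jump} $(h,u,i)$ is the path that follows $2^i$ heavy edges down from $u$, if it exists. Node $h$ computes the endpoint, length and signature of each jump. All stored signatures are truncated to $\lambda$ entries, so the table of jumps has size $\tO(n^2)$.

\paragraph{Estimates.}
For each source $s$ and vertex $u$ we maintain an estimate $\delta(s,u)$ and a list $\Sigma(s,u)$. Initially they hold the length and signature of the trivial path if $u=s$, and of the edge $(s,u)$ if it is an input edge. All other estimates are $\infty$. We then perform $cK\log^3n$ iterations of the following steps.

\begin{enumerate}
\item For all $s$ and $z$, find an input edge $(u,z)$ that minimizes $\delta(s,u)+w(u,z)$, and propose this value for $\delta(s,z)$. Edges leaving a source of in-degree zero are omitted.
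\item For all $s$ and $u$, all $h\in\Sigma(s,u)$ and all $i$, look up the jump $(h,u,i)$. If it exists and ends at $z$, propose $\delta(s,u)$ plus its length for $\delta(s,z)$.
\item Replace each estimate by its smallest proposal if that is an improvement. The new list is obtained by combining $\Sigma(s,u)$ with the signature of the edge or jump that was used, as for a concatenation.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:mssp}]
\emph{Complexity.} The trees are built in $\tO(1)$ rounds. Step~1 is a min-plus product of a matrix with $\sigma$ non-empty rows by a matrix with $m$ finite entries. The product also has at most $\sigma$ non-empty rows. The minimizer $u$ is obtained by appending identifiers as low-order digits. By Theorem~\ref{thm:mm} with $\rho_1=\rho_3=\sigma$ and $\rho_2=\max\{1,m/n\}$, the step takes $O(m^{1/3}\sigma^{2/3}/n+1)$ rounds. Steps~2 and~3 handle $\tO(\sigma n)$ records and take $\tO(1)$ rounds.

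\emph{Invariant.} Every finite estimate $\delta(s,u)$ is the length of an $s$--$u$ walk in $G^+$. Call it \emph{exact} if it equals $d(s,u)$. We claim that the list of an exact estimate is the signature of the shortest $s$--$u$ path. Indeed, an exact proposal must extend an exact estimate by a shortest path. By induction both parts have correct signatures, and neither was truncated. By uniqueness, their concatenation is the shortest path.

\emph{Progress.} Suppose that $s$ reaches $v$ in the input graph. Then the shortest $s$--$v$ path $P$ consists of input edges. Only its first edge can leave a source of in-degree zero, and the estimate at the head of that edge is exact from the start. So if $u\ne v$ is any later vertex of $P$, or that head itself, and $\delta(s,u)$ is exact, then Step~1 makes the next vertex of $P$ exact in one iteration.

Consider a piece of $P$ from Lemma~\ref{lem:led} that is a root path of $F_h$ led by $h$. For each $u$ on this piece, $h$ is a suffix minimum of the shortest $s$--$u$ path. Hence $h\in\Sigma(s,u)$ as soon as $\delta(s,u)$ is exact, and Step~2 then tries all the jumps $(h,u,i)$. A run of heavy edges is thus crossed in $O(\log n)$ iterations, following the binary expansion of its number of edges. Each light edge is crossed by Step~1. The whole piece takes $O(\log^2n)$ iterations, and $\delta(s,v)$ is exact after $O(K\log^3n)$ iterations.

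If $s$ does not reach $v$, then $\delta(s,v)$ is either infinite or exceeds $nW$ after rescaling, and we output $\infty$.
\end{proof}

\section{Application: Additive APSP}\label{sec:add}

The scheme of \cite{DHZ} trades the number of sources against the number of edges. With Theorem~\ref{thm:mssp}, dividing the number of sources by $\Delta$ pays for a factor of $\Delta^2$ in the number of edges. This is why $O(\log\log n)$ degree classes suffice.

\begin{proof}[Proof of Theorem~\ref{thm:add}]
Here $d$ denotes distance in the unweighted undirected input graph. Let
\[
\gamma=\frac1{2^{k+1}-1},\qquad \Delta_i=n^{\gamma(2^{k+1-i}-1)}\quad(0\le i\le k+1).
\]
Then $\Delta_0=n$, $\Delta_{k+1}=1$ and $\Delta_{i-1}=n^\gamma\Delta_i^2$. For $i\ge1$, sample $D_i\subseteq V$ at rate $c\log n/\Delta_i$. In particular $D_{k+1}=V$. W.h.p.\ $|D_i|=\tO(n/\Delta_i)$, and every vertex of degree at least $\Delta_i$ has a neighbor in $D_i$.

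In phase $i=1,\dots,k+1$ we compute estimates $\delta_i(u,v)$ for $u\in D_i$ and $v\in V$. Let $G_i$ contain all edges with an endpoint of degree less than $\Delta_{i-1}$. Also include, for each vertex of degree at least $\Delta_{i-1}$, one edge to a neighbor in $D_{i-1}$. Thus $G_1=G$, and $G_i$ has $O(n\Delta_{i-1})$ edges.

For each $u\in D_i$, add a new source $u'$ with a directed edge of weight $0$ to $u$. If $i\ge2$, also give $u'$ a directed edge of weight $\delta_{i-1}(x,u)$ to each $x\in D_{i-1}$ for which this value is finite. Let $\delta_i(u,v)$ be the distance from $u'$ to $v$ in the resulting graph.

\emph{Complexity.} The graph has at most $2n$ vertices, so the network simulates it with constant overhead. The new sources have in-degree zero. By Theorem~\ref{thm:mssp}, the number of rounds in the phase is
\[
\tO\left(\frac{(n\Delta_{i-1})^{1/3}(n/\Delta_i)^{2/3}}{n}+1\right)=\tO(n^{\gamma/3}).
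\]
For $k=\lceil\log\log n\rceil$ we have $n^\gamma\le2$.

\emph{Stretch.} Every finite estimate is the length of a walk in $G$, so $\delta_i\ge d$. We show by induction that $\delta_i(u,v)\le d(u,v)+2(i-1)$. Fix a shortest $u$--$v$ path. If all its vertices have degree less than $\Delta_{i-1}$, which is always the case for $i=1$, then it lies in $G_i$ and the estimate is exact.

Otherwise, let $z$ be its last vertex of degree at least $\Delta_{i-1}$. Let $x\in D_{i-1}$ be a neighbor of $z$ in $G_i$. The part of the path from $z$ to $v$ lies in $G_i$. Therefore
\[
\delta_i(u,v)\le\delta_{i-1}(x,u)+1+d(z,v)\le\bigl(d(u,z)+1+2(i-2)\bigr)+1+d(z,v)=d(u,v)+2(i-1).
\]
The estimates $\delta_{k+1}$ are defined for all pairs and have additive error at most $2k$.
\end{proof}

\section{Discussion}

Up to polylogarithmic factors, exact shortest paths in the \clique cost no more than the known bound for one sparse matrix product. Three questions remain.

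The first is the exponent of the logarithm. Our containers need paths of polylogarithmic length, which are explored one hop at a time. A sub-logarithmic exact algorithm would therefore need a different idea.

The second is derandomization. The hitting set algorithms used in \cite{DP} require each set to be known to some node. Here the sets to be hit, such as the good targets in Lemma~\ref{lem:structure}, are never computed.

The third is whether \emph{constant} additive error can be achieved in polylogarithmic time. For constant $k$, the bound of Theorem~\ref{thm:add} is still polynomial, although its exponent decreases exponentially with $k$.

\end{document}
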